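\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\dd}{{\mathrm d}}
\newcommand{\pa}{\partial}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\inn}[1]{\langle#1\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Trace}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Willmore energy and conformal eigenvalues]{The Li--Yau bound by the Willmore energy holds for all eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

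\begin{abstract}
Li and Yau showed that the first eigenvalue of a closed surface of unit area is at most twice the Willmore energy of any conformal immersion of the surface into a Euclidean space. We show that the $k$th eigenvalue is at most $2k$ times that energy, whatever the genus and codimension. The constant is optimal for every $k$, and the inequality is strict for $k\geq2$. More generally, we find the optimal constant in the lower bound, in terms of the $L^2$-norm of the mean curvature, for the number of negative eigenvalues of a Schr\"odinger operator on a closed submanifold of dimension at least two. The proofs rest on an extension of Hersch's centre of mass lemma from one measure to any finite number of measures.
\end{abstract}

\subjclass[2020]{Primary 58J50, Secondary 53C42, 35P15}
\keywords{conformal spectrum; Willmore energy; conformal volume; Schr\"odinger operator.}

\maketitle

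\section*{Introduction}

The \emph{$k$th conformal eigenvalue} $\Lambda_k$ of a closed surface with a conformal structure is the supremum of the $k$th positive eigenvalue of the Laplacian over the compatible metrics of unit area. The \emph{Willmore energy} $W(\psi)$ of a conformal immersion $\psi$ of the surface into a Euclidean space is the integral of its squared mean curvature.

For $k=1$, these are related by the inequalities of P.~Li and S.-T.~Yau \cite{LiYa},
$$
\Lambda_1\leq 2V_c\leq 2W(\psi)\,,
$$
where $V_c$ is the \emph{conformal volume} of the surface. Their test functions come from the lemma of J.~Hersch \cite{He}, which says that a measure on a sphere can be moved by a M\"obius transformation until its centre of mass is at the origin. To treat the $k$th eigenvalue in the same way, one has to do this for $k$ measures at once, and the M\"obius group has too few parameters.

For $k=2$, the missing parameters are supplied by N.~Nadirashvili's device of folding the sphere \cite{Na}. In this way, M.~Karpukhin and D.~Stern \cite{KaSt} obtained $\Lambda_2\leq4V_c$; see also \cite{EdGi}, and \cite{Pi,Kan} for refinements on tori. They raised the problem of finding families of test maps for $k>2$, noting that explicit families would give bounds of Li--Yau type. For such $k$, the decomposition method of \cite{Kor,GrNeYa} has been used by G.~Kokarev \cite{Ko1} to show that $\Lambda_k\leq c\,kW(\psi)$, with a constant $c$ which depends on the codimension; that dependence is removed for minimal submanifolds in \cite{Ko2}. This method does not give sharp constants. Sharp bounds for all $k$ are known on the $2$-sphere \cite{KNPP} and on the projective plane \cite{Kar}. Those rest on the existence theory for maximal metrics and on the special properties of harmonic maps from the $2$-sphere.

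Here we show that, \emph{for every closed surface, every branched conformal immersion $\psi$ of it into a Euclidean space, and every $k$,}
$$
\Lambda_k\leq 2k\,W(\psi)\,.
$$
The constant cannot be lowered for any $k$. This is a case of an inequality for Schr\"odinger operators: \emph{if\/ $\Delta-q$ has $k$ negative eigenvalues on a closed submanifold of Euclidean space of dimension $m\geq2$, then $\int q\leq mk\int|H|^2$}. For $k=1$, this is a theorem of A.~El~Soufi and S.~Ilias \cite{ElIl}, which extends results of \cite{Re,HaLo}. For general $k$, it was known with a constant depending on the dimension and codimension in place of $m$ \cite{Ko1}.

We do not obtain the stronger inequality $\Lambda_k\leq2kV_c$ in all cases. We prove it when the conformal structure is that of a minimal immersion into a sphere by first eigenfunctions; in general, we prove that $\Lambda_k\leq8kV_c$.

The main step is to show that \emph{any $k$ non-atomic signed measures on a sphere can be balanced simultaneously by a conformal map into a sphere of higher dimension, taken from an explicit finite-dimensional family}. The maps of this family are obtained by replacing the scalar parameters of a M\"obius transformation by $k\times k$ matrices. Their formula is borrowed from operator theory, where it is the transfer function associated with a row contraction \cite{Po,BaTrVi}.

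In \S\ref{sec:prelims}, we fix notation and describe these maps. In \S\ref{sec:main}, we prove the balancing theorem (Theorem \ref{th:balance}), estimate the energy of the maps by computing the Laplacian of the logarithm of a determinant, and deduce the eigenvalue bounds (Theorems \ref{th:Schr} and \ref{th:LY}). In \S\ref{sec:equality}, we show that the bounds are strict for $k\geq2$. Conformal volume is treated in \S\ref{sec:volume}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Eigenvalues and the Willmore energy}

Throughout, $(M,g)$ is a closed connected smooth Riemannian manifold of dimension $m\geq2$, not necessarily orientable, with volume measure $\omega_g$. We write $\Delta=-\operatorname{div}\operatorname{grad}$ for its Laplacian, and
$$
0=\lambda_0(g)<\lambda_1(g)\leq\lambda_2(g)\leq\cdots
$$
for the eigenvalues of $\Delta$, repeated according to multiplicity. When $m=2$, we set
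$$
\Lambda_k(M,[g])=\sup_{h\in[g]}\lambda_k(h)\Area(M,h)\,,
$$
where $[g]$ is the conformal class of $g$.

For a real function $q\in L^\infty(M)$, let $N(q)$ denote the number of negative eigenvalues of $\Delta-q$, counted with multiplicity. If $f\in H^1(M)$ is $L^2$-orthogonal to the corresponding eigenfunctions, then
\begin{equation}\label{variational}
\int_M qf^2\,\omega_g\leq\int_M|\dd f|^2\,\omega_g\,.
\end{equation}

By a \emph{branched conformal immersion} of a surface we mean any smooth map which is a conformal immersion outside a finite set.

\begin{defn}
A smooth map $\psi:(M,g)\to\RR^n$ is called \emph{admissible} if it is an isometric immersion, or if $m=2$ and it is a branched conformal immersion.
\end{defn}

For such a map, let $M_0$ be the set where it is immersive, and $g_\psi$ the metric which it induces there. Let $B$ be its second fundamental form and $H=\frac1m\Tr B$ its mean curvature vector. The \emph{Willmore energy} of $\psi$ is
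$$
W(\psi)=\int_{M_0}|H|^2\,\omega_{g_\psi}\,.
$$
We shall assume that this is finite, as there is otherwise nothing to prove. It is positive, since $M$ has no non-constant harmonic functions. For a minimal immersion into a unit sphere, $|H|=1$ and $W(\psi)$ is the volume.

For an admissible map and a smooth function $f$, each of the measures $|\dd f|^2\,\omega$ and $(\Delta f)\,\omega$ on $M_0$ is the same for $g_\psi$ as for $g$. Indeed, either the two metrics are equal, or $m=2$ and these measures are conformally invariant.

\subsection{Conformal volume}

The conformal transformations of the unit sphere $S^n\subset\RR^{n+1}$ multiply its metric by the functions
\begin{equation}\label{Ja}
J_a(x)=\frac{1-|a|^2}{(1-\inn{a,x})^2}\qquad(a\in\RR^{n+1},\ |a|<1)\,.
\end{equation}
The \emph{conformal volume} of a branched conformal immersion $\phi:M^2\to S^n$ is
$$
V_c(\phi)=\sup_{|a|<1}\int_M(J_a\circ\phi)\,\omega_{g_\phi}\,,
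$$
and $V_c(M,[g])$ is the infimum of $V_c(\phi)$ over all $n$ and all such $\phi$. Li and Yau \cite{LiYa} showed that
\begin{equation}\label{LiYau}
\Lambda_1(M,[g])\leq2V_c(M,[g])\,.
\end{equation}

\subsection{Conformal maps defined by contractions}\label{subsec:maps}

Fix $n$ and $k\geq1$, and give $\Ee=\RR\oplus(\RR^{n+1}\otimes\RR^k)$ its standard inner product. Let $\Bb_k$ be the compact convex set of linear maps $C:\Ee\to\RR^k$ of operator norm at most one. We write such a map as
$$
C(t,x\otimes\xi)=tv+Z(x)\xi\,,\qquad Z(x)=\sum_{i=0}^nx_iZ_i\,,
$$
where $v\in\RR^k$ and $Z_0,\ldots,Z_n$ are real $k\times k$ matrices. The condition $CC^\tp\leq I$ which defines $\Bb_k$ then reads
\begin{equation}\label{contraction}
vv^\tp+\sum_{i=0}^nZ_iZ_i^\tp\leq I\,.
\end{equation}
For $x\in S^n$, the matrix $Z(x)$ has operator norm at most one. Further, since $I-C^\tp C$ is positive semidefinite,
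\begin{equation}\label{isometric}
|C\zeta|=|\zeta|\quad\Longrightarrow\quad(I-C^\tp C)^{1/2}\zeta=0\ \text{ and }\ C^\tp C\zeta=\zeta\,.
\end{equation}

\begin{lem}\label{lem:finite}
For $C\in\Bb_k$, the set $\Sigma_C=\{x\in S^n:\det(I-Z(x))=0\}$ has at most $k$ points.
\end{lem}

\begin{proof}
For each $x\in\Sigma_C$, choose a unit vector $\xi$ with $Z(x)\xi=\xi$, and put $\zeta=(0,x\otimes\xi)$. Then $C\zeta=\xi$, so that $C^\tp\xi=\zeta$ by \eqref{isometric}. For two such points,
$$
\inn{\xi,\xi'}=\inn{C\zeta,\xi'}=\inn{\zeta,\zeta'}=\inn{x,x'}\inn{\xi,\xi'}\,.
$$
Hence distinct points of $\Sigma_C$ give orthogonal unit vectors in $\RR^k$.
\end{proof}

For $C\in\Bb_k$, $0<r\leq1$ and $x\in S^n$, set
\begin{equation}\label{defF}
\begin{aligned}
y_{C,r}(x)&=\bigl(I-rZ(x)\bigr)^{-1}v\ \in\RR^k,\\
w_{C,r}(x)&=\bigl(1,\,r\,x\otimes y_{C,r}(x)\bigr)\ \in\Ee,\\
F_{C,r}(x)&=(I-C^\tp C)^{1/2}\,w_{C,r}(x)\ \in\Ee.
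\end{aligned}
\end{equation}
These are smooth on $S^n$ when $r<1$, and on $S^n\setminus\Sigma_C$ when $r=1$. They are jointly continuous in $(C,r,x)$ wherever they are defined. We write $y_C$ and $F_C$ for $y_{C,1}$ and $F_{C,1}$.

\begin{lem}\label{lem:conformal}
With $y=y_{C,r}$ and $F=F_{C,r}$, we have
\begin{equation}\label{kernel}
\inn{F(x),F(x')}=1-\bigl(1-r^2\inn{x,x'}\bigr)\inn{y(x),y(x')}\,.
\end{equation}
In particular, $|F_{C,r}|\leq1$. The map $F_C$ has values in the unit sphere of\/ $\Ee$ and satisfies
\begin{equation}\label{chord}
|F_C(x)-F_C(x')|^2=|x-x'|^2\,\inn{y_C(x),y_C(x')}\,,
\end{equation}
so that $|\dd F_C(X)|=|y_C(x)|\,|X|$ for all $X\in T_xS^n$.
\end{lem}

\begin{proof}
Write $w=w_{C,r}$. Then $Cw(x)=v+rZ(x)y(x)=y(x)$, and so
$$
\inn{F(x),F(x')}=\inn{w(x),w(x')}-\inn{y(x),y(x')}\,,
$$
which is \eqref{kernel}. Putting $x'=x$ gives the statements on $|F|$, and then \eqref{chord} follows from $|x-x'|^2=2(1-\inn{x,x'})$. For the last statement, let $x'\to x$ in \eqref{chord}.
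\end{proof}

\begin{exm}
Let $k=1$, so that $v$ is a number and $a=(Z_0,\ldots,Z_n)$ is a vector. If $v^2+|a|^2=1$ and $v\neq0$, then $y_C^2=J_a$, and $F_C$ is a M\"obius transformation of $S^n$ onto a great sphere in $\Ee$. Thus Hersch's maps are included in our family.
\end{exm}

\section{Main results}\label{sec:main}

\subsection{Balancing several measures}

\begin{thm}\label{th:balance}
Let $\mu_1,\ldots,\mu_k$ be finite signed Borel measures on $S^n$ without atoms. Then there is $C\in\Bb_k$ such that
$$
\int_{S^n}F_C\,\dd\mu_j=0\qquad(j=1,\ldots,k)\,.
$$
\end{thm}

\begin{proof}
(a) \emph{We first solve the problem for $F_{C,r}$ with $r<1$ fixed.}

For $C\in\Bb_k$, let $G(C):\Ee\to\RR^k$ be the linear map whose $j$th row is the vector
$$
b_j(C)=\int_{S^n}w_{C,r}\,\dd\mu_j\ \in\Ee\,.
$$
This depends continuously on $C$. Give the space of linear maps $\Ee\to\RR^k$ the Hilbert--Schmidt inner product, and let $\Pi$ be the nearest point projection onto $\Bb_k$. By Brouwer's theorem, the map $C\mapsto\Pi(C+G(C))$ has a fixed point $C\in\Bb_k$. For this point,
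\begin{equation}\label{max}
\inn{G(C),C'}\leq\inn{G(C),C}\qquad\text{for all }C'\in\Bb_k\,.
\end{equation}

Take a singular value decomposition $G(C)=\sum_ls_l\,\xi_l\zeta_l^\tp$, where $s_l>0$ and $\{\xi_l\}\subset\RR^k$, $\{\zeta_l\}\subset\Ee$ are orthonormal sets (empty if $G(C)=0$). The map $C'=\sum_l\xi_l\zeta_l^\tp$ lies in $\Bb_k$, so \eqref{max} gives
$$
\sum_ls_l\leq\sum_ls_l\inn{\xi_l,C\zeta_l}\,.
$$
As $|C\zeta_l|\leq1$, it follows that $C\zeta_l=\xi_l$ for all $l$. By \eqref{isometric}, the map $(I-C^\tp C)^{1/2}$ annihilates each $\zeta_l$. The rows $b_j(C)$ of $G(C)$ are linear combinations of the $\zeta_l$; hence
$$
\int_{S^n}F_{C,r}\,\dd\mu_j=(I-C^\tp C)^{1/2}\,b_j(C)=0\,.
$$

(b) \emph{We now let $r$ tend to $1$.}

Choose $r_i<1$ with $r_i\to1$, and let $C_i$ be given by part (a). On passing to a subsequence, we may assume that $C_i\to C\in\Bb_k$. Then $F_{C_i,r_i}\to F_C$ at every point outside $\Sigma_C$, and that set is finite by Lemma \ref{lem:finite}. Since $|F_{C_i,r_i}|\leq1$ and the measures have no atoms, the result follows by dominated convergence.
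\end{proof}

\begin{cor}\label{cor:test}
Let $\phi:M\to S^n$ be a smooth map which is an immersion outside a finite set. Let $q\in L^\infty(M)$, and suppose that $k=N(q)\geq1$. Then there is $C\in\Bb_k$ such that
\begin{equation}\label{test}
\int_Mq\,\omega_g\leq\int_M|y_C\circ\phi|^2\,|\dd\phi|^2\,\omega_g\,.
\end{equation}
\end{cor}

\begin{proof}
Let $f_1,\ldots,f_k$ be orthonormal eigenfunctions of $\Delta-q$ with negative eigenvalues. Each fibre of $\phi$ is countable, so the measures $\mu_j=\phi_*(f_j\,\omega_g)$ have no atoms. Choose $C$ as in Theorem \ref{th:balance} and set $\varPhi=F_C\circ\phi$. This is smooth outside the closed countable set $\phi^{-1}(\Sigma_C)$. By Lemma \ref{lem:conformal}, it satisfies $|\varPhi|=1$ and $|\dd\varPhi|=|y_C\circ\phi|\,|\dd\phi|$ there.

We may assume that the right-hand side of \eqref{test} is finite. Then $\varPhi\in H^1(M,\Ee)$, since, in any chart, almost every line parallel to a coordinate axis misses the exceptional set. Each component of $\varPhi$ is orthogonal to $f_1,\ldots,f_k$, and so satisfies \eqref{variational}. Summing over the components gives \eqref{test}.
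\end{proof}

\subsection{The energy of the test maps}\label{subsec:energy}

Let $\sigma:\RR^n\to S^n$ be inverse stereographic projection,
$$
\sigma(x)=\frac{(1-|x|^2,\,2x)}{1+|x|^2}\,,\qquad|\dd\sigma_x(X)|=\frac{2|X|}{1+|x|^2}\,.
$$
Fix $C\in\Bb_k$ and $0<r\leq1$. Put $D=I+rZ_0$, and define a matrix-valued quadratic polynomial on $\RR^n$ by
\begin{align*}
P(x)&=(1+|x|^2)\bigl(I-rZ(\sigma(x))\bigr)\\
&=(I-rZ_0)-2r\sum_{i=1}^nx_iZ_i+|x|^2D\,.
\end{align*}
Its second derivatives are
\begin{equation}\label{second}
\pa_i\pa_jP=2\delta_{ij}D\,.
\end{equation}
Set $R=I-r^2\sum_{i=0}^nZ_iZ_i^\tp$; by \eqref{contraction}, $R\geq vv^\tp$. We have
\begin{equation}\label{defect}
\tfrac12(PD^\tp+DP^\tp)-\tfrac14\sum_{i=1}^n(\pa_iP)(\pa_iP)^\tp=R
\end{equation}
at every point of $\RR^n$. Indeed, this is immediate at $x=0$, and the left-hand side has zero derivative by \eqref{second}.

At points where $P$ is invertible, put
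$$
L_X=P^{-1}\pa_XP\quad(X\in\RR^n)\,,\qquad T=P^{-1}D\,,
$$
$$
\eta=P^{-1}v\,,\qquad\Theta=P^{-1}R\,(P^{-1})^\tp.
$$
Then \eqref{defect} gives, for any orthonormal basis $\{e_i\}$ of $\RR^n$,
\begin{equation}\label{Theta}
\eta\eta^\tp\leq\Theta=\tfrac12(T+T^\tp)-\tfrac14\sum_{i=1}^nL_{e_i}L_{e_i}^\tp\,.
\end{equation}

Now let $\psi:M\to\RR^n$ be admissible and put $\phi=\sigma\circ\psi$. We regard all the above quantities as functions on $M_0$ by composing them with $\psi$, and we calculate with the metric $g_\psi$. Since $y_{C,r}(\sigma(x))=(1+|x|^2)\,\eta(x)$,
\begin{equation}\label{density}
|y_{C,r}\circ\phi|^2\,|\dd\phi|^2=4m|\eta|^2\leq4m\Tr\Theta\,.
\end{equation}

At a point of $M_0$, choose the basis so that $e_a$ $(1\leq a\leq m)$ are tangent and $e_\nu$ $(m<\nu\leq n)$ are normal. Write $L_i=L_{e_i}$ and $H_\nu=\inn{H,e_\nu}$. With $\|\cdot\|$ denoting the Hilbert--Schmidt norm, define a non-negative function by
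\begin{equation}\label{Gamma}
\Gamma=m\sum_\nu\|L_\nu+H_\nu I\|^2+(m-2)\sum_a\|L_a\|^2+\sum_a\|L_a-L_a^\tp\|^2.
\end{equation}
This does not depend on the choice of such a basis.

\begin{lem}\label{lem:identity}
At the points of $M_0$ where $P$ is invertible,
\begin{equation}\label{identity}
4m\Tr\Theta+\Gamma=mk|H|^2-2\Delta\ln|\det P|\,.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{second}, the function $u=\ln|\det P|$ on $\RR^n$ satisfies
$$
\pa_Xu=\Tr L_X\,,\qquad\pa_X\pa_Xu=2|X|^2\Tr T-\Tr(L_X^2)\,.
$$
By the chain rule, its composition with $\psi$ therefore satisfies
$$
-\Delta u=2m\Tr T-\sum_a\Tr(L_a^2)+m\sum_\nu H_\nu\Tr L_\nu\,.
$$
On the other hand, \eqref{Theta} gives
$$
4m\Tr\Theta=4m\Tr T-m\sum_{i=1}^n\|L_i\|^2,
$$
and, since $\|L_a-L_a^\tp\|^2=2\|L_a\|^2-2\Tr(L_a^2)$, expanding \eqref{Gamma} gives
$$
\Gamma=m\sum_{i=1}^n\|L_i\|^2-2\sum_a\Tr(L_a^2)+2m\sum_\nu H_\nu\Tr L_\nu+mk|H|^2.
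$$
Adding the last two equations yields \eqref{identity}.
\end{proof}

\begin{prop}\label{prop:energy}
Let $\psi:M\to\RR^n$ be admissible, $\phi=\sigma\circ\psi$ and $C\in\Bb_k$. Then, with $\Theta$ and $\Gamma$ formed for $r=1$,
\begin{equation}\label{energy}
\int_M|y_C\circ\phi|^2|\dd\phi|^2\,\omega_g
\leq\int_{M_0}(4m\Tr\Theta+\Gamma)\,\omega_{g_\psi}\leq mk\,W(\psi)\,.
\end{equation}
\end{prop}

\begin{proof}
The first inequality follows from \eqref{density}. For the second, let $r<1$. Then $P$ is invertible on all of $\RR^n$, so that $\ln|\det P|$ defines a smooth function on the whole of $M$. Its Laplacian has integral zero for the metric $g$, and so also for $g_\psi$. Hence the left-hand side of \eqref{identity} has integral exactly $mk\,W(\psi)$. It is non-negative and, as $r\to1$, it converges to its value for $r=1$ at all points of $M_0$ outside the countable set $\phi^{-1}(\Sigma_C)$. The result follows from Fatou's lemma.
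\end{proof}

\subsection{The eigenvalue bounds}

\begin{thm}\label{th:Schr}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\geq2$, and let $\psi:M\to\RR^n$ be admissible. Then, for every real $q\in L^\infty(M)$,
\begin{equation}\label{Schr}
\int_Mq\,\omega_g\leq m\,N(q)\,W(\psi)\,.
\end{equation}
\end{thm}

\begin{proof}
If $N(q)=0$, put $f=1$ in \eqref{variational}. Otherwise, apply Corollary \ref{cor:test} to $\phi=\sigma\circ\psi$ and use Proposition \ref{prop:energy}.
\end{proof}

No sign condition is imposed on $q$. The constant $m$ is optimal in every dimension, since equality holds for the unit sphere $S^m$ with $q=m$, where $N(q)=1$.

\begin{thm}\label{th:LY}
Let $(M,g)$ be a closed connected surface, and let $\psi:M\to\RR^n$ be a branched conformal immersion. Then, for all $k\geq1$,
\begin{equation}\label{LYk}
\Lambda_k(M,[g])\leq2k\,W(\psi)\,.
\end{equation}
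For no value of $k$ can the factor $2k$ be replaced by a smaller constant.
\end{thm}

\begin{proof}
The map $\psi$ is admissible for every $h\in[g]$. Apply Theorem \ref{th:Schr} on $(M,h)$ to the constant function $q=\lambda_k(h)$, for which $N(q)\leq k$; this gives \eqref{LYk}. By a theorem of B.~Colbois and El~Soufi \cite{CoEl}, $\Lambda_k\geq8\pi k$ for every conformal class on a closed surface. As the round sphere has $W=4\pi$, it gives equality in \eqref{LYk} for all $k$.
\end{proof}

\begin{cor}\label{cor:minimal}
Let $\phi:M^2\to S^n$ be a minimal branched immersion of area $A$. Then every metric $h$ for which $\phi$ is weakly conformal satisfies $\lambda_k(h)\Area(M,h)\leq2kA$ for all $k$.
\qed
\end{cor}

\begin{rem}
(i) For the round sphere, Theorem \ref{th:LY} gives another proof of the equality $\Lambda_k(S^2)=8\pi k$ of \cite{KNPP}. For a branched covering of $S^2$ of degree $d$, it gives the bound $8\pi dk$, which also follows from that equality. In positive genus $d\geq2$, so any conformal immersion with $W<8\pi$ gives a better bound than all such coverings.

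(ii) Let $u:M^2\to S^p$ be a harmonic map, with energy $E(u)=\frac12\int_M|\dd u|^2\omega_g$. Its \emph{spectral index} \cite{Kar} is $N(|\dd u|^2)$. By Theorem \ref{th:Schr}, this is at least $E(u)/W(\psi)$ for every branched conformal immersion $\psi$ of the domain, whatever the value of $p$.
\end{rem}

\begin{rem}
For constant potentials and the induced metric, Theorem \ref{th:Schr} extends Reilly's inequality \cite{Re} to $\lambda_k\Vol(M)\leq mk\,W(\psi)$. Kokarev \cite[\S1.3]{Ko1} asked whether this holds with $c(m)k^{2/m}$ in place of $mk$. That follows directly from known results. By \cite[Theorem 2.1]{ElHaIl}, the eigenvalues $0<\mu_1\leq\mu_2\leq\cdots$ of $\Delta+\frac14m^2|H|^2$ satisfy
$$
\sum_{i=1}^k(\mu_{k+1}-\mu_i)^2\leq\frac4m\sum_{i=1}^k(\mu_{k+1}-\mu_i)\mu_i\qquad(k\geq1)\,,
$$
and, by \cite[Corollary 2.1]{ChYa}, any such sequence satisfies $\mu_{k+1}\leq(1+4/m)k^{2/m}\mu_1$. Since $\lambda_k\leq\mu_{k+1}$ and $\mu_1\Vol(M)\leq\frac14m^2W(\psi)$, we may take $c(m)=\frac14m(m+4)$. For surfaces, this gives the factor $3k$ rather than $2k$, and it applies only to the induced metric.
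\end{rem}

\section{The case of equality}\label{sec:equality}

When $N(q)=1$, equality holds in \eqref{Schr} for every minimal immersion into a unit sphere by first eigenfunctions, with $q=m$. It does not occur for any larger value of $N(q)$.

\begin{thm}\label{th:strict}
If $N(q)\geq2$, then the inequality \eqref{Schr} is strict.
\end{thm}

\begin{proof}
Suppose that equality holds, with $k=N(q)\geq1$; we shall show that $k=1$. Let $C$ be given by Corollary \ref{cor:test} for $\phi=\sigma\circ\psi$, and use the notation of \S\ref{subsec:energy} with $r=1$. The open set $M_1=M_0\setminus\phi^{-1}(\Sigma_C)$ has countable complement, and so is connected.

Both inequalities in \eqref{energy} must be equalities. Hence $v\neq0$, and on $M_1$ we have $\Gamma=0$ and $\Tr\Theta=|\eta|^2$. By \eqref{Theta} and \eqref{Gamma},
\begin{equation}\label{rigid}
\Theta=\eta\eta^\tp,\qquad L_\nu=-H_\nu I\,,\qquad L_a=L_a^\tp\,.
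\end{equation}

(a) \emph{The line spanned by $\eta$ is constant on $M_1$.}

Consider the matrix-valued $1$-form $L=P^{-1}\dd P$ on $M_1$. By \eqref{second} and \eqref{rigid}, its covariant derivative for the metric $g_\psi$ is
$$
(\nabla_{e_b}L)(e_a)=-L_bL_a+2\delta_{ab}T-\inn{H,B(e_a,e_b)}I\,.
$$
As $L$ has symmetric values, so has its covariant derivative. Taking $a\neq b$ shows that the $L_a$ commute with each other, and taking $a=b$ shows that $T$ is symmetric. Then $\dd T(e_a)=-L_aT$ is symmetric as well, so that each $L_a$ commutes with $T$. Now \eqref{Theta} and \eqref{rigid} give
$$
\eta\eta^\tp=T-\tfrac14\sum_aL_a^2-\tfrac14|H|^2I\,,
$$
hence each $L_a$ commutes with $\eta\eta^\tp$. Since $\eta\neq0$, it follows that $\dd\eta(e_a)=-L_a\eta$ is a multiple of $\eta$, which proves (a).

(b) \emph{The energy is that of a test map with $k=1$.}

By (a), $y_C\circ\phi=\rho\,\xi$ on $M_1$, for a fixed unit vector $\xi$ and a real function $\rho$. Put $v'=\inn{v,\xi}$ and $Z'_i=\inn{Z_i\xi,\xi}$. By \eqref{contraction}, these numbers define an element $C'$ of $\Bb_1$. Taking the inner product of the equation $(I-Z(\phi))\,y_C(\phi)=v$ with $\xi$ gives $(1-Z'(\phi))\rho=v'$. Thus $\rho=y_{C'}\circ\phi$ almost everywhere, and Proposition \ref{prop:energy} applied to $C'$ yields
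$$
mk\,W(\psi)=\int_M\rho^2\,|\dd\phi|^2\,\omega_g\leq m\,W(\psi)\,.
$$
Since $0<W(\psi)<\infty$, we conclude that $k=1$.
\end{proof}

\begin{cor}
Let $\psi:(M^2,h)\to\RR^n$ be a branched conformal immersion. Then $\lambda_k(h)\Area(M,h)<2k\,W(\psi)$ for all $k\geq2$.
\end{cor}

\begin{proof}
Let $q=\lambda_k(h)$. If $N(q)=k$, use Theorem \ref{th:strict}; if $N(q)<k$, use Theorem \ref{th:Schr}.
\end{proof}

\section{Bounds by the conformal volume}\label{sec:volume}

In the following case, Theorem \ref{th:LY} gives the exact analogue of \eqref{LiYau}.

\begin{prop}\label{prop:first}
Suppose that the conformal class $[g]$ on $M^2$ contains a metric induced by a minimal immersion into a unit sphere by first eigenfunctions. Then, for all $k\geq1$,
$$
\Lambda_k(M,[g])\leq k\,\Lambda_1(M,[g])\leq2k\,V_c(M,[g])\,.
$$
\end{prop}

\begin{proof}
Let $A$ be the area of that metric. Its first eigenvalue is $2$, so $2A\leq\Lambda_1(M,[g])$. Now apply Corollary \ref{cor:minimal} and \eqref{LiYau}.
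\end{proof}

For a general conformal class, we compare $|y_C|^2$ directly with the conformal factors \eqref{Ja}. Fix $C\in\Bb_k$ with $v\neq0$. For $x,x'\in S^n\setminus\Sigma_C$, put
$$
Y(x,x')=\inn{y_C(x),y_C(x')}\,,\qquad\theta(x)=|y_C(x)|^2>0\,,
$$
and define a point of the open unit ball by
$$
a(x)=\frac{\theta(x)-1}{\theta(x)+1}\,x\,.
$$

\begin{lem}\label{lem:two-point}
For all $x,x'\in S^n\setminus\Sigma_C$,
$$
Y(x,x')^2\leq2\theta(x)J_{a(x)}(x')+2\theta(x')J_{a(x')}(x)\,.
$$
\end{lem}

\begin{proof}
Put $\delta=\frac14|x-x'|^2=\frac12(1-\inn{x,x'})$, \ $s=\delta\theta(x)$ and $t=\delta\theta(x')$. From \eqref{Ja},
\begin{equation}\label{Jlower}
J_{a(x)}(x')=\frac{\theta(x)}{(1-\delta+s)^2}\geq\frac{\theta(x)}{(1+s)^2}\,,
\end{equation}
and similarly with $x$ and $x'$ interchanged. This settles the case $x=x'$, so let $\delta>0$.

By \eqref{chord}, $0\leq\delta Y\leq1$, and by the Cauchy--Schwarz inequality, $\delta Y\leq\gamma$ where $\gamma=\sqrt{st}$. Now
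$$
\frac s{1+s}+\frac t{1+t}=1-\frac{1-\gamma^2}{1+s+t+\gamma^2}\,.
$$
If $\gamma\geq1$, this is at least $1$. If $\gamma<1$ then, since $s+t\geq2\gamma$, it is at least $2\gamma/(1+\gamma)\geq\gamma$. In either case it is at least $\delta Y$, so that
$$
0\leq Y(x,x')\leq\frac{\theta(x)}{1+s}+\frac{\theta(x')}{1+t}\,.
$$
The result follows on squaring and using \eqref{Jlower}.
\end{proof}

\begin{thm}\label{th:volume}
Let $(M,g)$ be a closed connected surface. Then, for every real $q\in L^\infty(M)$,
$$
\int_Mq\,\omega_g\leq8\,N(q)\,V_c(M,[g])\,.
$$
In particular, $\Lambda_k(M,[g])\leq8k\,V_c(M,[g])$ for all $k\geq1$.
\end{thm}

\begin{proof}
As before, we may assume that $k=N(q)\geq1$. Let $\phi:M\to S^n$ be a branched conformal immersion, and let $\mu=\phi_*\omega_{g_\phi}$, so that $\int J_a\,\dd\mu\leq V_c(\phi)$ whenever $|a|<1$. Choose $C$ as in Corollary \ref{cor:test}. If $v=0$, then $\int_Mq\,\omega_g\leq0$ and we are done. Otherwise, since $|\dd\phi|^2\omega_g=2\,\omega_{g_\phi}$,
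\begin{equation}\label{qtheta}
\int_Mq\,\omega_g\leq2\int\theta\,\dd\mu\,.
\end{equation}

Let $K$ be a compact subset of $S^n\setminus\Sigma_C$, and consider the symmetric $k\times k$ matrix $U=\int_Ky_Cy_C^\tp\,\dd\mu$. Then $(\Tr U)^2\leq k\Tr(U^2)$. With Lemma \ref{lem:two-point}, this gives
\begin{align*}
\Bigl(\int_K\theta\,\dd\mu\Bigr)^2
&\leq k\int_K\!\int_KY(x,x')^2\,\dd\mu(x')\,\dd\mu(x)\\
&\leq4k\int_K\theta(x)\int_KJ_{a(x)}(x')\,\dd\mu(x')\,\dd\mu(x)\\
&\leq4k\,V_c(\phi)\int_K\theta\,\dd\mu\,.
\end{align*}
Hence $\int_K\theta\,\dd\mu\leq4k\,V_c(\phi)$. Let $K$ increase to $S^n\setminus\Sigma_C$, which has full $\mu$-measure, substitute in \eqref{qtheta}, and take the infimum over $\phi$. The statement on $\Lambda_k$ follows as in the proof of Theorem \ref{th:LY}.
\end{proof}

\begin{rem}
Let $c_k$ be the least constant such that $\Lambda_k\leq c_k\,kV_c$ for all closed surfaces. The sphere shows that $c_k\geq2$, and $c_1=c_2=2$ by \cite{LiYa,KaSt}. Theorem \ref{th:volume} gives $c_k\leq8$ for all $k$. We do not know whether $c_k=2$ for $k\geq3$.
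\end{rem}

\end{document}
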